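\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,noend]{algorithm2e}
\usepackage[round]{natbib}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hr}{\widehat\rho}
\newcommand{\tr}{\widetilde\rho}
\DeclareMathOperator{\dist}{dist}

\title{Learning arbitrary latent tree models\\ from few samples and few queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to fit a latent tree model when the correlations between the $n$ observed variables are known up to an additive error $\epsilon$. We give an algorithm, polynomial in $n$ and $1/\epsilon$, that returns a latent tree model whose correlations are all within $158\epsilon$ of the true ones. Nothing is assumed about the degrees, the diameter or the edge correlations. Consequently, the optimal number $O(\epsilon^{-2}\log n)$ of samples suffices to learn every latent tree model in this sense, and the guarantee is stable under misspecification. If a fraction $\delta$ of the pairs may be inaccurate, the running time becomes nearly linear in $n$. For fixed $\epsilon$ and $\delta$ the algorithm then queries $O(n\log(n)/\delta)$ correlations, and $\Omega(n/\delta)$ queries are necessary.
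\end{abstract}

\section{Introduction}

A latent tree model describes $n$ observed variables as the visible part of a Markov random field on a tree. These models are standard in phylogenetics and network tomography, and in machine learning they serve as a tractable substitute for general graphical models; see \citet{Z18} for a survey. In the Gaussian and the symmetric binary case, the correlation $\rho_{ij}$ of two observed variables is the product of the edge correlations on the path between them. Hence $d(i,j)=-\log|\rho_{ij}|$ is a tree metric, and most learning algorithms start from this metric.

Data determine the metric very unevenly. A sample of size $N$ gives every correlation up to an additive error $\epsilon$ of order $\sqrt{\log(n)/N}$. The error in $d(i,j)$ is then about $\epsilon e^{d(i,j)}$, and distances above $\log(1/\epsilon)$ are lost. We ask whether such data can always be turned, efficiently, into a latent tree model that is as accurate as the data.

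\subsection*{Structure learning}

\citet{DLZ24} recover a latent tree of maximum degree $\Delta$ from an optimal number $O(\Delta n\log_\Delta n)$ of exact distances. For estimated distances, their guarantee needs a lower bound on the edge lengths and a sample size exponential in the diameter of the tree. Methods that use only short distances need polynomially many samples \citep{ESSW99,CTAW11}. Methods that estimate the hidden variables need polylogarithmically many when all edges are strong enough \citep{DMR11a,MRS13}. These bounds require the edge correlations to stay away from $0$ and $1$. Otherwise no fixed sample size identifies the tree, and \citet{M07} and \citet{DMR11b} return a partial forest instead.

Without assumptions, one can still ask for an accurate \emph{model}. \citet{FK99} gave a guarantee of this kind that deteriorates with the smallest correlation. \citet{CGG01} removed this dependence for two-state models, and \citet{CDDK23} improved the bounds for Ising models. These results concern the whole distribution, and their sample sizes are polynomial in $n$.

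\citet{BK20} proposed to ask only for accurate low-order marginals, which suffice for predicting a variable from a few others. In the work closest to ours, \citet{BBK21} showed that $O(\epsilon^{-2}\log n)$ samples are then enough for every tree Ising model without external field, provided that \emph{all} nodes are observed. We know of no comparable earlier result with latent nodes.

\subsection*{Our contributions}

Our main result, Theorem~\ref{th:main}, takes a matrix that is entrywise within $\epsilon$ of the correlation matrix of some latent tree model. It returns a latent tree model whose correlations are within $158\epsilon$ of that matrix's tree model. The factor does not depend on $n$ or on the tree. The result has three consequences.

\begin{enumerate}
\item Every latent tree model can be learned in polynomial time, by a latent tree model, at the minimax rate $\sqrt{\log(n)/N}$ for the largest error in a correlation. For Ising models the same rate holds in total variation for all marginals of any fixed order (Theorems~\ref{th:sample} and~\ref{th:marg}).
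\item For an arbitrary correlation matrix, we find a latent tree model whose error is within a constant factor of the best possible, up to a chosen resolution (Corollary~\ref{cor:agnostic}).
\item Accuracy on all but a fraction $\delta$ of the pairs can be reached in nearly linear time, from logarithmically many samples and with no degree bound. For large $n$ the number of queries is optimal up to a factor $O(\log n)$ (Theorems~\ref{th:query} and~\ref{th:lower}).
\end{enumerate}

The empirical correlation matrix has the same entrywise accuracy, but it is not a tree model. The fitted model has $O(n)$ parameters, supports inference by message passing, and displays every quartet that the correlations resolve robustly. We do not claim closeness of the whole distribution, which is impossible with logarithmically many samples. We have not optimized the constants.

\section{Preliminaries and basic results}

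\subsection{Tree correlation matrices}

Let $T$ be a tree whose vertex set contains $[n]=\{1,\ldots,n\}$. The vertices in $[n]$ are \emph{observed} and the others are \emph{latent}. We write $\overline{uv}$ for the path between $u$ and $v$. Given edge correlations $\theta_e\in[-1,1]$, put
\[
\rho_{uv}=\prod_{e\in\overline{uv}}\theta_e,\qquad \rho_{uu}=1 .
\]

\begin{defn}
A matrix $(\rho_{ij})_{i,j\in[n]}$ of this form is a \emph{tree correlation matrix}. The set of all such matrices is $\cT_n$. We write $\|A\|_\infty=\max_{i,j}|A_{ij}|$ and $\dist(A)=\inf_{\rho\in\cT_n}\|A-\rho\|_\infty$.
\end{defn}

Observed nodes may be internal, degrees are arbitrary, and the values $\theta_e\in\{-1,0,1\}$ are allowed. Taking absolute values or a principal submatrix gives another tree correlation matrix. If $v$ is the vertex common to the three paths between $i$, $a$ and $j$, then
\begin{equation}\label{eq:three}
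\rho_{ia}\rho_{aj}=\rho_{av}^2\,\rho_{ij}.
\end{equation}

\subsection{The four-point condition and the rooted form}

Suppose that all $\theta_e$ are positive. We regard $T$ as a continuous tree in which $e$ has length $-\log\theta_e$, and we put $\rho_{pq}=e^{-d(p,q)}$ for any two points $p,q$, including points inside edges. Then
\begin{equation}\label{eq:triangle}
\rho_{ab}\ge\rho_{ap}\rho_{pb},\qquad\text{with equality if }p\in\overline{ab}.
\end{equation}
The four-point condition \citep{B74} says that, for any $r,a,i,j$, not necessarily distinct,
\begin{equation}\label{eq:four}
\rho_{ra}\rho_{ij}\ge\min\{\rho_{ri}\rho_{aj},\ \rho_{rj}\rho_{ai}\}.
\end{equation}
If we fix a root $r$ and set $w_i=\rho_{ri}$, this means that $U_{ij}=\rho_{ij}/(w_iw_j)$ satisfies the ultrametric inequality $U_{ij}\ge\min\{U_{ia},U_{aj}\}$. We use the following classical converse.

\begin{lem}\label{lem:rooted}
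Let $w_1,\ldots,w_n>0$. Let $(U_{ij})_{i\ne j}$ be symmetric, with $0\le U_{ij}\le w_i^{-2}$ and $U_{ij}\ge\min\{U_{ia},U_{aj}\}$ for distinct $i,j,a$. Then the matrix with unit diagonal and off-diagonal entries $w_iw_jU_{ij}$ lies in $\cT_n$. It is realized by a tree with leaf set $[n]$ that can be found in time $O(n^3)$.
\end{lem}

\begin{proof}
For each $\lambda$, the relation ``$i=j$ or $U_{ij}\ge\lambda$'' is an equivalence relation. The classes of all these relations, ordered by inclusion, form a rooted tree whose leaves are the singletons. Give the leaf $i$ the value $w_i^{-2}$, and give every larger class the smallest value of $U$ within it. Values do not decrease away from the root, and only the root can have value zero. The last common ancestor of $i$ and $j$ has value $U_{ij}$.

On each edge let $\theta_e$ be the square root of the value of the parent divided by the value of the child. Then $\theta_e\in[0,1]$, and the product along $\overline{ij}$ telescopes to $w_iw_jU_{ij}$.
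\end{proof}

\subsection{Fitting a tree to noisy data}

\citet{ABFPT99} used the rooted form to fit \emph{distances} in the maximum norm. They take $w$ from one row of the data and fit $U$ by single linkage, which gives a $3$-approximation. They also showed that approximation within a factor below $9/8$ is NP-hard. Their choice of $w$ fails under additive noise in the correlations, because $\rho_{ri}$ may be far below the noise level. \citet{BBK21} reach distant nodes by chaining short distances, which relies on the nodes of the true path being observed.

We keep the single linkage step, but we do not estimate the correlations with any root. We take \emph{any} weights that satisfy, within the noise, the inequalities~\eqref{eq:four} that a root would satisfy. Such weights can be very different from every row of $\rho$. The main work is to show that they are good enough.

\section{The new algorithm}

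The input is a number $\epsilon\in(0,1)$ and a symmetric matrix $\hr$ with unit diagonal and entries in $[-1,1]$. The algorithm first removes the signs and then calls two operations, \textsc{balance} and \textsc{link}.

\medskip
\begin{algorithm}[H]
\caption{\textsc{fit}$(\hr,\epsilon)$}\label{alg:fit}
Form the graph on $[n]$ in which $i\ne j$ are adjacent if $|\hr_{ij}|>2\epsilon$\;
\For{each connected component $B$}{
Choose signs $s_i$, $i\in B$, with $s_is_j\hr_{ij}>0$ on the edges of a spanning tree of $B$\;
Set $z_{ij}\leftarrow|\hr_{ij}|$ for $i,j\in B$\;
$w\leftarrow\textsc{balance}(z,\epsilon)$\;
$R\leftarrow\textsc{link}(z,w,\epsilon)$\;
Set $\tr_{ij}\leftarrow s_is_jR_{ij}$ for $i,j\in B$\;
}
Set $\tr_{ij}\leftarrow0$ for $i,j$ in different components\;
Return $\tr$ and a tree that realizes it\;
\end{algorithm}
\medskip

The following theorem is proved in Section~\ref{sec:analysis}.

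\begin{thm}\label{th:main}
Suppose that $\|\hr-\rho\|_\infty\le\epsilon$ for some $\rho\in\cT_n$. Then Algorithm~\ref{alg:fit} uses $O(n^4\epsilon^{-1}\log(2/\epsilon))$ arithmetic operations and returns $\tr\in\cT_n$ with
\[
\|\tr-\rho\|_\infty\le158\,\epsilon .
\]
\end{thm}

\subsection{The operation ``balance''}

Given positive weights $w$, call a triple $(i,j;a)$ of nodes of $B$, not necessarily distinct, \emph{violated} if
\begin{equation}\label{eq:violated}
w_a(z_{ij}+2\epsilon)<\min\{w_i(z_{aj}-\epsilon),\ w_j(z_{ai}-\epsilon)\}.
\end{equation}
After taking logarithms, the requirement that no triple is violated is a system of max-atoms. We solve it by the usual monotone iteration for such systems \citep{BNR08}.

\medskip
\begin{algorithm}[H]
\caption{\textsc{balance}$(z,\epsilon)$}
Set $w_a\leftarrow1$ for all $a\in B$\;
\While{some triple $(i,j;a)$ is violated}{
$w_a\leftarrow(1+\epsilon)w_a$\;
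}
Return $w$\;
\end{algorithm}
\medskip

\begin{lem}\label{lem:balance}
Let $\rho$ be a tree correlation matrix on $B$ with all entries at least $\epsilon^n$, and let $\|z-\rho\|_\infty\le\epsilon$. Then no weight ever exceeds $\epsilon^{-n}$, and \textsc{balance} stops after $O(n^2\epsilon^{-1}\log(2/\epsilon))$ updates.
\end{lem}

\begin{proof}
Fix $r\in B$ and put $w^*_a=\epsilon^{-n}\rho_{ra}\in[1,\epsilon^{-n}]$. We show that $w\le w^*$ throughout. This holds at the start. If it holds and $(i,j;a)$ is violated, then
\[
(1+\epsilon)w_a\rho_{ij}\le w_a(z_{ij}+2\epsilon)
<\min\{w_i\rho_{aj},w_j\rho_{ai}\}
\le\min\{w^*_i\rho_{aj},w^*_j\rho_{ai}\}
\le w^*_a\rho_{ij},
\]
where the last step is~\eqref{eq:four}. So the updated weight is still at most $w_a^*$. Each weight is therefore updated at most $n\log(1/\epsilon)/\log(1+\epsilon)$ times.
\end{proof}

An update affects $O(n^2)$ triples, so the list of violated triples can be maintained with $O(n^2)$ operations per update.

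\subsection{The operation ``link''}

A \emph{chain} from $i$ to $j$ is a sequence $i=a_0,a_1,\ldots,a_k=j$ of distinct observed nodes. It need not follow the tree. The operation \textsc{link} lowers all correlations by a safety margin, rescales them by the weights, and applies single linkage. We write $t_+=\max\{t,0\}$.

\medskip
\begin{algorithm}[H]
\caption{\textsc{link}$(z,w,\epsilon)$}
\For{distinct $i,j\in B$}{
$\displaystyle U_{ij}\leftarrow\max_{\text{chains from $i$ to $j$}}\ \min_{1\le t\le k}\ \frac{(z_{a_{t-1}a_t}-157\epsilon)_+}{w_{a_{t-1}}w_{a_t}}$\;
$R_{ij}\leftarrow w_iw_jU_{ij}$\;
}
Set the diagonal of $R$ to $1$ and return $R$\;
\end{algorithm}
\medskip

All values $U_{ij}$ can be read from a maximum spanning tree, in time $O(n^3)$.

\begin{lem}\label{lem:link}
If no triple is violated, then $R$ is a tree correlation matrix, and $R_{ij}\ge z_{ij}-157\epsilon$ for all $i,j$.
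\end{lem}

\begin{proof}
The inequality follows by considering the chain $i,j$. Concatenating chains and removing loops gives $U_{ij}\ge\min\{U_{ia},U_{aj}\}$. By Lemma~\ref{lem:rooted}, it remains to check that $U_{ij}\le w_i^{-2}$.

Let $a$ be the second node of an optimal chain from $i$ to $j$. The triple $(i,i;a)$ is not violated, so $w_i(z_{ia}-\epsilon)\le(1+2\epsilon)w_a$. Since $z_{ia}\le1$, this implies $w_i(z_{ia}-157\epsilon)_+\le w_a$. Hence $U_{ij}\le(z_{ia}-157\epsilon)_+/(w_iw_a)\le w_i^{-2}$.
\end{proof}

\section{The approximation guarantee}\label{sec:analysis}

\subsection{Proof of Theorem~\ref{th:main}}

If $i$ and $j$ lie in different components, then $|\rho_{ij}|\le3\epsilon$, so the output $0$ is accurate.

Fix a component $B$. On its edges, $|\rho_{ij}|>\epsilon$ and $\rho_{ij}$ has the sign of $\hr_{ij}$. Applying~\eqref{eq:three} along the spanning tree gives
\[
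\rho_{ij}=s_is_j|\rho_{ij}|\qquad\text{and}\qquad|\rho_{ij}|\ge\epsilon^n\qquad\text{for all }i,j\in B.
\]
We may therefore replace $\rho$ by $|\rho|$ on $B$. It still satisfies $\|z-\rho\|_\infty\le\epsilon$.

Lemma~\ref{lem:balance} gives the running time. By Lemma~\ref{lem:link}, $R$ is realized by a tree with leaf set $B$. We restore the signs on the edges at the leaves, and we join the trees of the components by edges of correlation zero. Thus $\tr\in\cT_n$. Lemma~\ref{lem:link} also gives $R_{ij}\ge\rho_{ij}-158\epsilon$.

For the upper bound, fix $i\ne j$. We may assume that $U_{ij}>0$. Put $x_a=\sqrt{U_{ij}}\,w_a$ for all $a\in B$, so that $R_{ij}=x_ix_j$. Consecutive nodes $a,b$ of an optimal chain satisfy $z_{ab}-157\epsilon\ge x_ax_b$, and hence
\[
\rho_{ab}\ge x_ax_b+156\epsilon .
\]
No triple is violated, and condition~\eqref{eq:violated} is unchanged when the weights are rescaled. Dividing the negation of~\eqref{eq:violated} by the product of the three weights, and using $\|z-\rho\|_\infty\le\epsilon$, gives hypothesis~\eqref{eq:hyp} below. Lemma~\ref{lem:main} now yields $R_{ij}\le\rho_{ij}+60\epsilon$. \hfill$\square$

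\subsection{The main technical lemma}

\begin{lem}\label{lem:main}
Let $\rho$ be a tree correlation matrix with positive entries. Let $x_a>0$ be numbers such that, for all observed nodes $u,v,a$, not necessarily distinct,
\begin{equation}\label{eq:hyp}
\frac{\rho_{uv}+3\epsilon}{x_ux_v}\ge\min\left\{\frac{\rho_{ua}-3\epsilon}{x_ux_a},\ \frac{\rho_{av}-3\epsilon}{x_ax_v}\right\}.
\end{equation}
Suppose that $i\ne j$ are joined by a chain in which consecutive nodes $a,b$ satisfy $\rho_{ab}\ge x_ax_b+156\epsilon$. Then $\rho_{ij}\ge x_ix_j-60\epsilon$.
\end{lem}

Each use of~\eqref{eq:hyp} shortens a chain at the price of an error. Repeated halving would lose a factor $\log n$ even if all $x_a$ were equal, as in the tree approximation of \citet{G87}. Step~1 below avoids this loss for nodes of comparable weight by using the unknown tree. The other steps show that the errors from different weights form a geometric series.

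\begin{proof}
Let $y_a$ be the integer power of $2$ with $y_a\le x_a<2y_a$. We call it the \emph{class} of $a$. Put
\[
L(a,b)=\frac{\rho_{ab}}{x_ax_b},\qquad \tau(a,b)=\frac{3\epsilon}{y_ay_b}.
\]
Hypothesis~\eqref{eq:hyp} implies
\begin{equation}\label{eq:T}
L(u,v)\ge\min\{L(u,a)-\tau(u,a),\ L(a,v)-\tau(a,v)\}-\tau(u,v).
\end{equation}
We refer to this as \eqref{eq:T} \emph{through $a$}. Call a chain \emph{strong} if consecutive nodes satisfy $L(a,b)\ge1+13\tau(a,b)$. The given chain is strong, because $x_ax_b<4y_ay_b$. A \emph{run} is a chain whose nodes all have the same class.

\medskip\noindent
\emph{Step 1. If $a_0,\ldots,a_k$ is a strong run with $k\ge1$, then $L(a_0,a_k)\ge1+7\tau(a_0,a_k)$.}

All pairs in the run have the same value $\tau$. Put $\Lambda=1+13\tau$ and $L=L(a_0,a_k)$. We prove $L\ge\Lambda-6\tau$ by induction on $k$. The case $k=1$ is clear. For $k\ge2$, the induction hypothesis and \eqref{eq:T} through $a_{k-1}$ give the preliminary bound
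\begin{equation}\label{eq:prelim}
L\ge\Lambda-8\tau\ge\Lambda/4 .
\end{equation}

Suppose that $L<\Lambda-6\tau$. For an observed node $b$ and a point $p$ of the tree, put $f_b(p)=\rho_{bp}/x_b$. Applying \eqref{eq:T} to the pair $(a_0,a_0)$ through $a_1$ gives
\[
f_{a_0}(a_0)^2=L(a_0,a_0)\ge\Lambda-2\tau>L .
\]
In the same way, $f_{a_k}(a_k)^2>L$. By~\eqref{eq:triangle}, the product $f_{a_0}f_{a_k}$ equals $L$ everywhere on $\overline{a_0a_k}$. By continuity, this path contains a point $p$ with
\[
f_{a_0}(p)=f_{a_k}(p)=\sqrt L .
\]

The paths $\overline{a_{t-1}a_t}$ together cover $\overline{a_0a_k}$, so one of them contains $p$. For that $t$ we have $f_{a_{t-1}}(p)f_{a_t}(p)=L(a_{t-1},a_t)\ge\Lambda$. Hence some node $a$ of the run has $f_a(p)\ge\sqrt\Lambda$. By~\eqref{eq:triangle}, both $L(a_0,a)$ and $L(a,a_k)$ are at least $\sqrt{L\Lambda}$. Now \eqref{eq:T} through $a$ gives $L\ge\sqrt{L\Lambda}-2\tau$. Together with~\eqref{eq:prelim}, this yields
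\[
\Lambda-L=\bigl(\sqrt{L\Lambda}-L\bigr)\bigl(1+\sqrt{\Lambda/L}\bigr)\le2\tau\cdot3,
\]
a contradiction.

\medskip\noindent
\emph{Step 2. Let $a_0,\ldots,a_k,u$ be a strong chain in which $a_0,\ldots,a_k$ is a run and $u$ has a higher class. Then $L(a_0,u)\ge1+11\tau(a_0,u)$.}

This is clear if $k=0$. Otherwise, note that $\tau(a_0,a_k)\ge2\tau(a_0,u)$ and $\tau(a_k,u)=\tau(a_0,u)$. By Step~1 and the definition of a strong chain,
\[
L(a_0,a_k)-\tau(a_0,a_k)\ge1+12\tau(a_0,u),\qquad
L(a_k,u)-\tau(a_k,u)\ge1+12\tau(a_0,u).
\]
The claim follows from \eqref{eq:T} through $a_k$.

\medskip\noindent
\emph{Step 3. Along a shortest strong chain from $i$ to $j$, the classes are first nondecreasing and then nonincreasing.}

Otherwise the chain contains a stretch $v,a_0,\ldots,a_k,u$ in which $a_0,\ldots,a_k$ is a run and both $v$ and $u$ have higher classes. Then $\tau(v,a_0)$ and $\tau(a_0,u)$ are both at least $2\tau(v,u)$. Using Step~2 for the second inequality, we get
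\[
L(v,a_0)-\tau(v,a_0)\ge1+24\tau(v,u),\qquad
L(a_0,u)-\tau(a_0,u)\ge1+20\tau(v,u).
\]
By \eqref{eq:T} through $a_0$, we have $L(v,u)\ge1+19\tau(v,u)$. Deleting $a_0,\ldots,a_k$ therefore leaves a shorter strong chain, which is impossible.

\medskip\noindent
\emph{Step 4. Let $s$ be a node of highest class in a shortest strong chain from $i$ to $j$. Then $L(i,s)\ge1-3\tau(i,s)$ and $L(j,s)\ge1-3\tau(j,s)$.}

By symmetry it suffices to consider $i$. Split the part of the chain from $i$ to $s$ into maximal runs. By Step~3 their classes increase. Starting from the last run and moving back, we show that the first node $b$ of each run satisfies
\begin{equation}\label{eq:down}
L(b,s)\ge1-3\tau(b,s).
\end{equation}
Consider the last run. If $b\ne s$, then \eqref{eq:down} follows from Step~1. If $b=s$, apply \eqref{eq:T} to the pair $(s,s)$ through a neighbour of $s$ in the chain, which gives $L(s,s)\ge1-\tau(s,s)$.

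Now let $b$ and $b'$ be the first nodes of two consecutive runs, and suppose that \eqref{eq:down} holds for $b'$. Step~2 gives $L(b,b')-\tau(b,b')\ge1$. Since $y_{b'}\ge2y_b$, we also have
\[
L(b',s)-\tau(b',s)\ge1-4\tau(b',s)\ge1-2\tau(b,s).
\]
So \eqref{eq:T} through $b'$ gives \eqref{eq:down} for $b$. The first node of the first run is $i$, which completes the step.

\medskip
Finally, $\tau(i,s)$ and $\tau(j,s)$ are at most $\tau(i,j)$. By Step~4 and \eqref{eq:T} through $s$, we have $L(i,j)\ge1-5\tau(i,j)$. Multiplying by $x_ix_j<4y_iy_j$ gives $\rho_{ij}\ge x_ix_j-60\epsilon$.
\end{proof}

\subsection{Unknown noise level and arbitrary input}

\begin{cor}\label{cor:agnostic}
Let $\hr$ be any symmetric matrix with unit diagonal and entries in $[-1,1]$, and let $\epsilon_0\in(0,1)$. With $O(n^4\epsilon_0^{-1}\log(2/\epsilon_0))$ operations one can find $\tr\in\cT_n$ such that
\[
\|\tr-\hr\|_\infty\le318\max\{\dist(\hr),\epsilon_0\}.
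\]
\end{cor}

\begin{proof}
Run \textsc{fit} for all values $\epsilon=\epsilon_0,2\epsilon_0,4\epsilon_0,\ldots$ below $1$, and abandon an execution as soon as a weight exceeds $\epsilon^{-n}$. By Lemma~\ref{lem:link}, every completed execution returns an element of $\cT_n$. Among these matrices and the identity matrix, return the one closest to $\hr$.

Let $\epsilon$ be the first term of the doubling sequence that exceeds $\dist(\hr)$. It is at most $2\max\{\dist(\hr),\epsilon_0\}$. If $\epsilon<1$, then by Lemma~\ref{lem:balance} and Theorem~\ref{th:main} this execution is completed, and its output is within $159\epsilon$ of $\hr$. If $\epsilon\ge1$, the identity matrix is close enough.
\end{proof}

\section{The query complexity}

We now assume that $\hr$ is accessible only through an oracle that returns one entry per query, as in \citet{LTVZ21} and \citet{DLZ24}. Accuracy on every pair requires $\Omega(n^2)$ queries, since a single correlated pair may be hidden among independent variables. We therefore allow a fraction $\delta$ of the pairs to be inaccurate. The algorithm sorts the nodes by their correlations with a small random sample, a standard device in property testing \citep{GGR98}, and applies \textsc{fit} to a few representatives.

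\medskip
\begin{algorithm}[H]
\caption{\textsc{sparsefit}$(\hr,\epsilon,\delta)$}\label{alg:sparse}
Draw $m=\lceil3\delta^{-1}\log n\rceil$ independent uniform \emph{landmarks} from $[n]$\;
For each $i\in[n]$, query its \emph{profile}, the vector of all $\hr_{is}$ with $s$ a landmark\;
\For{$i=1,\ldots,n$}{
If some centre has a profile within $3\epsilon$ of that of $i$ in the maximum norm, put $i$ in the \emph{bag} of the first such centre; otherwise make $i$ the centre of a new bag\;
}
Divide each bag into as few \emph{groups} as possible of size at most $\delta n$\;
Independently choose a uniform representative of each group, and let $r(i)$ be the representative of the group of $i$\;
Query all pairs of representatives and apply \textsc{fit} to them\;
Attach every other node $i$ to $r(i)$ by an edge of correlation $1$\;
\end{algorithm}

\subsection{The upper bound}

\begin{thm}\label{th:query}
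Let $1/n\le\delta\le1$, and suppose that $\|\hr-\rho\|_\infty\le\epsilon$ for some $\rho\in\cT_n$. Algorithm~\ref{alg:sparse} makes
\[
O\left(\frac{n\log n}{\delta}+\frac{\log^2n}{\delta^2\epsilon^4}\right)
\]
queries and uses $n\,(\log(n)/(\delta\epsilon))^{O(1)}$ operations. It returns $\tr\in\cT_n$ such that
\[
\E\,\#\bigl\{(i,j)\in[n]^2:\ |\tr_{ij}-\rho_{ij}|>174\epsilon\bigr\}\le4\delta n^2 .
\]
\end{thm}

\begin{proof}
We first count the groups. Cut the subtree spanned by the landmarks at the landmarks and at its branching vertices. This gives at most $2m$ paths, where a single vertex counts as a path. Assign each observed node $i$ to a path $\overline{pq}$ that contains the vertex of the subtree closest to $i$. For a landmark $s$, we have $\rho_{is}=\rho_{ip}\rho_{ps}$ or $\rho_{is}=\rho_{iq}\rho_{qs}$, according to the side of $\overline{pq}$ on which $s$ lies.

So if two nodes are assigned to the same path, and their pairs $(\rho_{ip},\rho_{iq})$ lie in the same square of side $\epsilon$, then their profiles differ by at most $3\epsilon$. They cannot both be centres. Hence there are at most $2m\lceil2/\epsilon\rceil^2$ bags. The number of groups exceeds this by at most $2/\delta$, so it is $O(m/\epsilon^2)$. The bounds on queries and operations follow.

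Call two nodes $i,i'$ \emph{far} if $|\rho_{ij}-\rho_{i'j}|>8\epsilon$ for more than $\delta n$ values of $j$. Two nodes in the same bag have profiles within $6\epsilon$ of each other, so $|\rho_{is}-\rho_{i's}|\le8\epsilon$ for every landmark $s$. The probability that some bag contains two far nodes is thus at most $n^2(1-\delta)^m\le1/n\le\delta$. Condition on landmarks for which this does not happen.

Let $I$ and $J$ be independent uniform nodes. They lie in the same group with probability at most $\delta$. Since $J$ is independent of $(I,r(I))$, and $I,r(I)$ are not far,
\begin{equation}\label{eq:swap1}
|\rho_{IJ}-\rho_{r(I)J}|\le8\epsilon
\end{equation}
except with probability $\delta$. Given that $I$ and $J$ lie in two specified different groups, the triples $(r(I),J,r(J))$ and $(I,J,r(J))$ have the same distribution. By the same argument, the event that the groups differ and
\begin{equation}\label{eq:swap2}
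|\rho_{r(I)J}-\rho_{r(I)r(J)}|\le8\epsilon
\end{equation}
fails has probability at most $\delta$.

Finally, $\tr_{IJ}=\tr_{r(I)r(J)}$, which is within $158\epsilon$ of $\rho_{r(I)r(J)}$ by Theorem~\ref{th:main}. When \eqref{eq:swap1} and \eqref{eq:swap2} hold, $|\tr_{IJ}-\rho_{IJ}|\le174\epsilon$. The four exceptional probabilities add up to at most $4\delta$.
\end{proof}

\subsection{The lower bound}

The leading term in Theorem~\ref{th:query} is optimal up to the logarithm, even for an exact oracle. The construction is the familiar one for clustering with same-cluster queries; compare \citet{MS17}.

\begin{thm}\label{th:lower}
Let $1/n\le\delta\le1/52$. Consider a randomized algorithm with an exact oracle. Suppose that, for every $\rho\in\cT_n$, the expected number of pairs $(i,j)$ with $|\tr_{ij}-\rho_{ij}|\ge1/2$ is at most $\delta n^2$. Then on some input the algorithm makes $\Omega(n/\delta)$ queries in expectation.
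\end{thm}

\begin{proof}
Let $k=\lfloor1/(13\delta)\rfloor$, so that $4\le k\le n/13$. For each of $k$ colours, give that colour to $\lfloor n/(2k)\rfloor\ge n/(4k)$ fixed \emph{reference} nodes. The remaining nodes, at least $n/2$ of them, are \emph{free} and get independent uniform colours. Put $\rho_{ij}=1$ if $i$ and $j$ have the same colour, and $\rho_{ij}=0$ otherwise. This is a tree correlation matrix. Suppose that the expected number of queries is at most $nk/128$.

Fix a free node $i$, and condition on all other colours and on the randomness of the algorithm. Consider the fictitious execution in which every query $(i,j)$ with $j\ne i$ is answered by $0$. Its first $\lfloor k/4\rfloor$ such queries involve at most $k/4$ colours. Call the other colours \emph{untested}. If the colour of $i$ is untested, the real execution agrees with the fictitious one until the latter stops or makes a further query involving $i$. There are two cases.

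If the fictitious execution makes more than $k/4$ queries involving $i$, then the conditional expected number of real queries involving $i$ is at least $(3/4)(k/4)$. Let $q_i$ be the probability of this case. Each query involves two nodes, so $(3k/16)\sum_iq_i\le nk/64$. That is, $\sum_iq_i\le n/12$.

Otherwise, the output is the same for all untested colours of $i$. Let $j$ be a reference node of an untested colour. As the colour of $i$ ranges over the untested colours, $\rho_{ij}$ takes both values $0$ and $1$, so $\tr_{ij}$ is wrong by at least $1/2$ for one of them. The conditional expected number of errors in row $i$ is therefore at least
\[
\frac1k\cdot\frac{3k}4\cdot\frac n{4k}=\frac{3n}{16k}.
\]

Summing over the free nodes, the expected number of errors is at least
\[
\Bigl(\frac n2-\frac n{12}\Bigr)\frac{3n}{16k}=\frac{5n^2}{64k}>\frac{n^2}{13k}\ge\delta n^2,
\]
a contradiction.
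\end{proof}

\section{Statistical guarantees}

Every $\rho\in\cT_n$ is the correlation matrix of a Gaussian latent tree model, possibly degenerate. It is also the correlation matrix of an Ising latent tree model, in which one vertex receives a uniform sign, and each edge $e$ independently preserves the sign with probability $(1+\theta_e)/2$. In both cases our algorithms return a model of the same family. Below, $C$ denotes an absolute constant.

\subsection{Correlations}

\begin{thm}\label{th:sample}
Let $X\in\mathbb{R}^n$ have mean zero, unit variances, correlation matrix $\Sigma$, and $\max_i\E X_i^4\le\kappa$. Let $\eta\in(0,1/2)$. From $N$ independent copies of $X$ one can compute, in time polynomial in $n$ and $N$, a matrix $\tr\in\cT_n$ such that, with probability at least $1-\eta$,
\[
\|\tr-\Sigma\|_\infty\le318\dist(\Sigma)+C\sqrt{\frac{\kappa\log(n/\eta)}N}.
\]
In particular, the first term vanishes for every Gaussian or Ising latent tree model.
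\end{thm}

\begin{proof}
The variance of $X_iX_j$ is at most $\kappa$. Let $\hr_{ij}$ be the median-of-means estimate of $\E X_iX_j$, clipped to $[-1,1]$, and let $\hr_{ii}=1$. With probability at least $1-\eta'$, this estimator has error at most $\sqrt{32\kappa\log(1/\eta')/N}$ \citep[Theorem~2]{LM19}. By the union bound with $\eta'=\eta/n^2$, with probability at least $1-\eta$,
\[
\|\hr-\Sigma\|_\infty\le\epsilon_0:=8\sqrt{\kappa\log(n/\eta)/N}.
\]
If $\epsilon_0\ge1$ the theorem is trivial. Otherwise apply Corollary~\ref{cor:agnostic}, noting that $\dist(\hr)\le\dist(\Sigma)+\epsilon_0$.
\end{proof}

The rate is optimal. Consider the $\lfloor n/2\rfloor$ models in which one pair $(2j-1,2j)$ has correlation $3\epsilon\le1/2$ and all other variables are independent. Each has Kullback--Leibler divergence at most $9\epsilon^2$ from the product distribution, and an estimate with error at most $\epsilon$ identifies $j$. By Fano's inequality, $N=\Omega(\epsilon^{-2}\log n)$ samples are needed for large $n$.

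If $\Sigma\in\cT_n$ and $N=C\kappa\epsilon^{-2}\log(n/\eta)$, the same estimates form an oracle for Theorem~\ref{th:query} with probability at least $1-\eta$. Each query is answered from two columns of the data. For fixed $\kappa$, $\epsilon$, $\delta$ and $\eta$, the whole procedure then takes $O(\log n)$ samples and $n(\log n)^{O(1)}$ time, on every tree.

The algorithms use only the product formula and entrywise accuracy. They therefore also apply to the Gaussian correlations underlying a non-paranormal tree model, which can be estimated entrywise at the same rate through Kendall's $\tau$ \citep{LHYLW12}.

\subsection{Marginals of Ising models}

\begin{thm}\label{th:marg}
Let $P$ be any Ising latent tree model. From $N$ samples one can compute in polynomial time an Ising latent tree model $\widetilde P$ with the following property. With probability at least $1-\eta$, for all $k$ and all sets $S$ of $k$ observed nodes,
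\[
d_{\mathrm{TV}}(P_S,\widetilde P_S)\le Ck2^{k/2}\sqrt{\frac{\log(n/\eta)}N}.
\]
\end{thm}

\begin{proof}
By Theorem~\ref{th:sample}, it suffices to show that $d_{\mathrm{TV}}(P_S,\widetilde P_S)\le k2^{k/2}\zeta$, where $\zeta=\|\tr-\rho\|_\infty$. For $A\subseteq S$, let $m_A$ and $\widetilde m_A$ be the expectations of $\prod_{i\in A}X_i$ in the two models. Both vanish if $|A|$ is odd.

Let $|A|$ be even. Then $m_A$ is the product of $\theta_e$ over the edges that split $A$ into two odd parts. For any perfect matching $M$ of $A$, the paths $\overline{ij}$, $ij\in M$, use these edges an odd number of times and all other edges an even number of times. Hence
\[
\prod_{ij\in M}\rho_{ij}=c_Mm_A\qquad\text{with }c_M\in[0,1].
\]
A matching with the fewest edges in total has edge-disjoint paths, and for it $c_M=1$. The same holds in the second model, with constants $\widetilde c_M$.

By symmetry, assume that $|m_A|\ge|\widetilde m_A|$, and choose $M$ with $c_M=1$. Comparing the two products factor by factor gives $|m_A-\widetilde c_M\widetilde m_A|\le k\zeta/2$. If $m_A$ and $\widetilde m_A$ have the same sign, this implies $|m_A-\widetilde m_A|\le k\zeta/2$. Otherwise it implies $|m_A|\le k\zeta/2$. In both cases $|m_A-\widetilde m_A|\le k\zeta$. By the Cauchy--Schwarz inequality and Parseval's identity,
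\[
d_{\mathrm{TV}}(P_S,\widetilde P_S)\le\frac12\Bigl(\sum_{A\subseteq S}(m_A-\widetilde m_A)^2\Bigr)^{1/2}\le k2^{k/2}\zeta.\qedhere
\]
\end{proof}

\begin{rem}[Structure]
The fitted tree also carries topological information. If $\overline{ij}$ and $\overline{kl}$ meet in that tree, then $|\tr_{ij}\tr_{kl}|\le|\tr_{ik}\tr_{jl}|$ by~\eqref{eq:three}. So it separates $\{i,j\}$ from $\{k,l\}$ whenever the inequality $|\rho_{ij}\rho_{kl}|>|\rho_{ik}\rho_{jl}|$ survives all entrywise perturbations of size $158\epsilon$. This holds for all such quartets at once, even when other parts of the tree cannot be identified.
\end{rem}

\begin{rem}[Goodness of fit]
The residual $\|\tr-\hr\|_\infty$ in Corollary~\ref{cor:agnostic} lies between $\dist(\hr)$ and $318\max\{\dist(\hr),\epsilon_0\}$. It therefore gives a polynomial-time test of whether \emph{some} latent tree fits the correlations. With probability at least $1-\eta$, the test distinguishes $\Sigma\in\cT_n$ from $\dist(\Sigma)\ge C\sqrt{\kappa\log(n/\eta)/N}$.
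\end{rem}

\end{document}
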